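\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\Han{{\mathbb H}^{\rm an}}
\def\cH{{\mathcal H}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\fa{{\mathfrak a}}
\def\ft{{\mathfrak t}}
\def\bU{\bar U}
\def\pr{\operatorname{pr}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\sg{\operatorname{sg}}
\def\pf{\noindent{\bf Proof.} }
\begin{document}

\title[Aubert duality preserves unitarity]{Aubert duality preserves unitarity for all reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We prove that the Aubert dual of a unitarizable irreducible representation is unitarizable, for every connected reductive group over every non-archimedean local field. We show moreover that an irreducible representation is unitarizable exactly when the associated module over a twisted graded Hecke algebra is. The proof is local and makes no assumption on the residual characteristic. Its main ingredient is a way of computing Jacquet modules on compact open subgroups which is valid for wildly ramified representations.

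\tableofcontents

\section{Introduction}

The aim of this article is to prove that the Aubert involution respects unitarity. The problem appears as soon as one tries to carry non-tempered representations from one group to another. In [Ba], Badulescu extends the Jacquet-Langlands correspondence to the Grothendieck groups of $GL_n(F)$ and $GL_r(D)$ and shows that it commutes with the involution up to sign. With the residual spectrum and the trace formula, he then obtains unitarizability results for duals of square-integrable representations of $GL_r(D)$. That method needs automorphic forms and is tied to particular groups, but its conclusions make sense for any group. Let $G$ be the group of points of a connected reductive group over a non-archimedean local field $F$, let $\pi$ be an irreducible smooth complex representation of $G$, and let $\hat\pi$ be its dual in the sense of [Au]. Two questions arise:

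1) if $\pi$ is unitarizable, is $\hat\pi$ unitarizable?

2) does unitarizability depend only on the Weyl group data and the reducibility points attached to the cuspidal support, so that it can be transported from one group to another?

For $GL_n$, a positive answer to the first question was conjectured by Bernstein [Be] and proved by Tadi\'c [Ta]. For $GL_r(D)$ it follows from the classification of the unitary dual ([BR], [Sec], [BHLS]). It has long been expected in general (see [At]). For classical groups, the duals of discrete series are studied in [Ha] and in Arthur's work [Ar].

The second question was settled for Iwahori-spherical representations by Barbasch and Moy ([BM1], [BM2]), and this gives the first in that case (see also [Qi]). Their theorem was extended in [BC] and [Ci] to blocks having a suitable type. These results start from a construction of types, and the general constructions exclude small residual characteristics (see [AFMO]). Without types, Solleveld [So1] has attached to every unitary cuspidal pair $(M,\sigma)$ a twisted graded Hecke algebra $\HH$. He proves that its finite-dimensional modules with real weights form a category equivalent to that of the representations of finite length whose cuspidal supports are real twists of $\sigma$. Whether this equivalence respects unitarity is left open there.

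We answer both questions for every $G$ and every $F$.

\medskip
\noindent{\bf Theorem.} {\it a) An irreducible representation of $G$ is unitarizable if and only if its Aubert dual is.

b) An irreducible representation of $G$ is unitarizable if and only if the corresponding $\HH$-module is.}
\medskip

The precise statements are Theorems \ref{equiv} and \ref{main}. On the side of $\HH$, the involution is a twist by a sign character, which visibly preserves unitarity. So the work lies in b).

In Section 3 we show that Solleveld's equivalence matches Hermitian forms. A positive form on a tempered representation $\tau$ then corresponds to a definite form on the $\HH$-module, of some sign $\epsilon(\tau)$. Vogan's deformation method [Vo], used as in [BM1], reduces everything to proving that these signs are all $+1$. This is the real difficulty, since continuity alone does not compare a discrete series with the unitary principal series. In Section 4 we show that a wrong sign would force some tempered representation to be contained in its Aubert dual after restriction to every compact open subgroup.

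To exclude this we need to read the exponents of a Jacquet module on compact open subgroups. This is done in Section 2. The property required is the one isolated by Dat [Da] under the name of {\it idempotent $P$-bon}. He established it for minimal parabolic subgroups, and for linear and classical groups (with $p\neq2$ for the latter) by using the theory of types. We obtain it, with complex coefficients, for an arbitrary group. The idea is to attach to a representation of a Moy-Prasad group a family of subcomplexes of a spherical building, and to move in the affine building until all of them are completely reducible in the sense of Serre [Ser]. The descent is modelled on the one used by Moy and Prasad [MP] to define depth. For groups acting on trees, types have been constructed by another geometric method in [JW].

\section{Jacquet modules computed on compact subgroups}

We write $\cH(H)$ for the Hecke algebra of a group $H$, with its usual involution $f^*(g)=\overline{f(g^{-1})}$. If $A$ is a compact group, $e_A$ is its normalized Haar measure, and $e_\rho$ is the central idempotent of an irreducible representation $\rho$ of $A$. Representations of compact groups are always given an invariant inner product.

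Let $\cB(G)$ be the extended building and $G_x$ the stabilizer of a point $x$. For a subgroup $N$ put $N_x=N\cap G_x$. If $P=LU$ is a parabolic subgroup, $\bar P=L\bU$ is its opposite, $A_L$ is the split centre of $L$, and $V_U$ is the unnormalized Jacquet module of $V$. The space $\ft_L=X_*(A_L)\otimes\R$ acts on $\cB(L)\subset\cB(G)$ by translations, which do not change $L_x$. An irreducible representation of $L_x$ is {\it cuspidal} if it has no non-zero vector fixed by $N_x$, whenever $N$ is the unipotent radical of a proper parabolic subgroup of $L$. This section is devoted to the following theorem.

\begin{theo}\label{compact}
Let $V_0\neq0$ be an admissible representation of $G$. There exist

- a parabolic subgroup $P=LU$, a point $x\in\cB(L)$ and a cuspidal representation $\rho$ of $L_x$ such that $e_\rho(V_0)_U\neq0$,

- an element $a\in A_L$ with $|\alpha(a)|>1$ for every root $\alpha$ in $U$,

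- compact open subgroups $H_1,\dots,H_n$ of $G$, self-adjoint idempotents $p_i\in\cH(H_i)$ and elements $q_i\in p_i\cH(H_i)p_i$,

\noindent such that the following holds for every admissible representation $V$ of $G$.

a) We have $\dim e_\rho V_U=\dim p_iV$ for all $i$.

b) If $V$ has a non-degenerate invariant Hermitian form, then
$$|\det(a\mid e_\rho V_U)|^{-2}=\prod_{i=1}^n\det(q_i\mid p_iV).$$
\end{theo}

Let $K_x^s$, $s>0$, be the Moy-Prasad subgroups ([KP], \S13.2). Put $K_x^{s+}=\bigcup_{t>s}K_x^t$ and $K_x=K_x^{0+}$. Write $N_x^s=N\cap K_x^s$ and $N_x^+=N\cap K_x$. We omit $x$ when it is fixed. The groups $K^s$ are normal in $G_x$, their jumps are discrete, and $[K,K^s]\subset K^{s+}$. They have the usual product decompositions along the root subgroups of any apartment through $x$, and so does $U_x$. On the root subgroup of $\alpha$, level $s$ at $x+\xi$ is level $s-\alpha(\xi)$ at $x$.

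The directions at $x$ in the reduced building form a spherical building ([KL], \S4.4). We take as its simplices the germs of the vector facets defined by {\it all} the relative roots, so it need not be thick. In an apartment through $x$, a direction $\xi$ defines a parabolic subgroup $P_\xi=L_\xi U_\xi$. We allow $\xi=0$, with $P_0=G$. Changing the apartment conjugates the pair $(P_\xi,L_\xi)$ by an element of $(P_\xi)_xK$. For small $\varepsilon>0$ we have $U_{\xi+\varepsilon\zeta}=U_\xi(U_\zeta\cap L_\xi)$. The link of the simplex of $\xi$ is the building of directions of $L_\xi$ at $x$.

Two remarks will be used repeatedly. Let $\theta$ be an irreducible representation of $K$. Suppose that $A,A'\subset K$ are normalized by subgroups $Q,Q'$ respectively, and that $K=QQ'$. Then
\begin{equation}\label{r1}
\theta^A\neq0\ \text{ and }\ \theta^{A'}\neq0\quad\Longrightarrow\quad e_Ae_{A'}\theta\neq0 .
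\end{equation}
Indeed some $e_Aqq'e_{A'}=qe_Ae_{A'}q'$ is non-zero on $\theta$. Secondly, for compact groups,
\begin{equation}\label{r2}
A''=(A''\cap A)(A''\cap A')\quad\Longrightarrow\quad e_Ae_{A'}=e_Ae_{A''}e_{A'} .
\end{equation}
We also recall a known lemma ([Da], \S2, [CMO]).

\begin{lemma}\label{iwa}
Let $J=NH\bar N$ be a compact open subgroup such that the product map is bijective and $H$ normalizes $N$ and $\bar N$. For every irreducible representation $\rho$ of $H$, there is a unique irreducible representation $\tilde\rho$ of $J$ with $e_Ne_{\bar N}e_\rho\tilde\rho\neq0$. We have $\tilde\rho^N\simeq\tilde\rho^{\bar N}\simeq\rho$, and $e_N$, $e_{\bar N}$ induce isomorphisms between these two spaces. Every irreducible representation $E$ of $J$ with $E^N\neq0$ and $E^{\bar N}\neq0$ is of this form.
\end{lemma}

\pf The map $f\mapsto fe_Ne_{\bar N}$ is an isomorphism of $H$-bimodules from $\cH(H)$ onto $e_N\cH(J)e_{\bar N}=\bigoplus_E\Hom(E^{\bar N},E^N)$. Compare the irreducible constituents, and take adjoints for the assertion on $e_{\bar N}$.\qed

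\medskip
The proof of the theorem has four steps.

\medskip
\noindent{\bf (a) Good representations}
\medskip

For an irreducible representation $\theta$ of $K$ and $s>0$, put
$$\Delta^s(\theta)=\{\xi:\ \theta\text{ has a non-zero vector fixed by }U_\xi^s\}.$$
This does not depend on the apartments chosen, since $P_\xi$ is well defined up to $K$-conjugacy. It is a subcomplex of the building of directions. It increases with $s$, and it is the whole building for large $s$.

Call a subcomplex {\it split} if it is empty, or if one of its maximal simplices has an opposite in it. Call it {\it convex} if it contains the geodesic between any two of its points which are not opposite. We say that $\theta$ is {\it good above} $r$ if $\Delta^s(\theta)$ is split for all $s>r$, and {\it good} if this holds for $r=0$. The same definitions apply to representations of $L^+$, with the directions of $L$.

\begin{lemma}\label{sphere}
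Let $\Delta$ be convex and split, $C$ a maximal simplex of $\Delta$, and $\xi\in\Delta$. There is an apartment in which the sphere spanned by $C$ contains $\xi$ and is contained in $\Delta$.
\end{lemma}

\pf This is a standard argument (cf. [Ser], \S2). Let $C'$ be a maximal simplex with an opposite in $\Delta$. By convexity $C'$ spans a sphere $S'\subset\Delta$, and $\Delta$ coincides with $S'$ near any interior point $c'$ of $C'$. So every geodesic of $\Delta$ ending at $c'$ can be prolonged, inside $S'$, to length $\pi$. Hence every point of $\Delta$ has an opposite in $\Delta$, and the above applies to every maximal simplex.

Now let $C'$ be a maximal simplex containing $\xi$, and let $c,c'$ be interior points of $C,C'$. Prolong the geodesic from $c$ to $c'$ to a point $\bar c\in\Delta$ opposite to $c$ (take $\bar c=c'$ if $c'$ is already opposite). In an apartment containing $c$ and $\bar c$, the sphere spanned by $C$ lies in $\Delta$. It contains our geodesic, which starts inside $C$. So it contains $c'$, and hence $C'$.\qed

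\begin{lemma}\label{convex}
If $\theta$ is good above $r$, then $\Delta^s(\theta)$ is convex for all $s>r$.
\end{lemma}

\pf By descending induction on the jumps, we may assume that $\Delta^{s+}$ is convex and split. Let $\xi,\xi'\in\Delta^s$ be non-opposite. Since $\Delta^s$ is closed, it suffices to show that $\xi+\varepsilon\xi'\in\Delta^s$.

By Lemma \ref{sphere} there is an apartment containing $\xi$ and $\xi'$ in which $\eta=-\xi'-\varepsilon\xi$ belongs to $\Delta^{s+}$. We have $K=P_\eta^+P_{\xi'}^+$, so \eqref{r1} gives $e_{U_\eta^{s+}}e_{U_{\xi'}^s}\theta\neq0$. A root which is negative on $\xi$ is positive on $\eta$ or on $\xi'$. Hence \eqref{r2} gives
$$e_{\bU_\xi^{s+}}e_{U_{\xi'}^s}\theta\neq0 .$$
The group $B=(U_{\xi'}\cap L_\xi)^s$ normalizes $\bU_\xi^{s+}$. So $\theta$ has a non-zero vector fixed by $B\bU_\xi^{s+}$.

The group $B\bU_\xi^{s+}$ is normalized by $\bU_\xi^+$, because $[\bU_\xi^+,B]\subset\bU_\xi^{s+}$. Since $K=P_\xi^+\bU_\xi^+$, a second use of \eqref{r1} gives $e_{U_\xi^s}e_B\theta\neq0$. Finally $U_\xi^sB=U^s_{\xi+\varepsilon\xi'}$.\qed

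\medskip
Let $P=P_\xi=LU$, and let $\rho$ be an irreducible representation of $L^+$. We say that $\theta$ {\it lies over $\rho$ at level $s$} if $e_{U^s}e_{\bU^s}e_\rho\theta\neq0$. It then lies over $\rho$ at all higher levels.

\begin{lemma}\label{levi}
Suppose that $\theta$ lies over $\rho$ at level $s$.

a) For every parabolic subgroup $LU'$ with Levi factor $L$, the space $\theta^{U'^s}$ is non-zero, and its irreducible constituents under $L^s$ are those of $\rho$.

b) The link of the simplex of $\xi$ in $\Delta^s(\theta)$ is $\Delta^s(\rho)$. If $\Delta^s(\rho)$ is split, so is $\Delta^s(\theta)$. The converse holds if $\Delta^s(\theta)$ is convex.
\end{lemma}

\pf a) Let $E$ and $\bar E$ be non-zero $L^s$-isotypic components of $\theta^{U^s}$ and $\theta^{\bU^s}$. Since $[U^+,L^s]\subset U^s$, the space $E$ is stable under $U^+$. Likewise $\bar E$ is stable under $\bU^+$. As $K=\bU^+L^+U^+$ and $\theta$ is irreducible, $lE$ is not orthogonal to $\bar E$ for some $l\in L^+$. So the constituents of the two spaces form a single $L^+$-orbit, which is that of the constituents of $\rho$. By \eqref{r2}, neither $e_{U'^s}e_\rho$ nor $e_{\bU'^s}e_\rho$ vanishes on $\theta$. The same argument then applies to $U'$.

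b) Let $\zeta$ be a direction of $L$. By a), each of the conditions $\pm\xi+\varepsilon\zeta\in\Delta^s(\theta)$ is equivalent to $\zeta\in\Delta^s(\rho)$. This identifies the link. Suppose that $\zeta$ is interior to a maximal simplex of $\Delta^s(\rho)$ and that $-\zeta\in\Delta^s(\rho)$; take $\zeta=0$ if that complex is empty. Then $\pm(\xi+\varepsilon\zeta)$ show that $\Delta^s(\theta)$ is split.

Conversely, let $\Delta^s(\theta)$ be convex and split. By Lemma \ref{sphere}, a maximal simplex containing $\xi$ spans a sphere in $\Delta^s(\theta)$. The link in this sphere is empty, or contains a maximal simplex of $\Delta^s(\rho)$ together with an opposite.\qed

\medskip
\noindent{\bf (b) Existence of good representations}
\medskip

A {\it datum} is a quadruple $(P,x,\rho,r)$, where $P=LU$, $x\in\cB(L)$, $r\geq0$, and $\rho$ is a good irreducible representation of $L_x^+$ such that
$$\Delta^{r+}(\rho)=\emptyset,\qquad e_{U_x^{r+}}e_{\bU_x^{r+}}e_\rho V_0\neq0 .$$
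Data exist: take $P$ minimal and $r$ large. Given a datum, $V_0$ contains an irreducible representation $\theta$ of $K_x$ lying over $\rho$ at level $r+$. By Lemma \ref{levi}, $\theta$ is good above $r$, and the simplex of $P$ is maximal in $\Delta^{r+}(\theta)$.

\begin{lemma}\label{descent}
Let $\theta\subset V_0$ be a representation of $K_x$ which is good above $r>0$. Let $C$ be a maximal simplex of $\Delta^r(\theta)$, with $C$ empty if this complex is empty. Let $P=LU$ be the parabolic subgroup defined by $C$ in an apartment where $-C\subset\Delta^{r+}(\theta)$. Then there is a datum $(P,y,\rho,r')$ with $y\in x+\ft_L$, $r'<r$ and $\rho\subset\theta^{U_x^r}$.
\end{lemma}

\pf By \eqref{r1}, the space $e_{U_x^r}e_{\bU_x^{r+}}\theta$ is non-zero. Let $\rho$ be an irreducible $L_x^+$-subrepresentation of it. Lemmas \ref{convex} and \ref{levi} show that $\rho$ is good above $r$. The maximality of $C$ gives $\Delta^r(\rho)=\emptyset$, so $\rho$ is good.

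Put $y=x+\varepsilon\xi$, with $\xi$ interior to $C$ ($\xi=0$ if $C$ is empty). For $r'<r$ close enough to $r$, we have $U_y^{r'+}\subset U_x^r$ and $\bU_y^{r'+}\subset\bU_x^{r+}$. So $(P,y,\rho,r')$ is a datum.\qed

\begin{lemma}\label{exist}
For some $x$, the space $V_0$ contains a good representation of $K_x$.
\end{lemma}

\pf Choose a datum $(P,x,\rho,r)$ with $\dim L$ maximal, and $r_1>r$ with $\Delta^{r_1}(\rho)=\emptyset$. Let $e\in\cH(L^{r_1})$ be the sum of the central idempotents of the constituents of $\rho|_{L^{r_1}}$. An irreducible representation $\rho'$ of $L^+$ with $e\rho'\neq0$ has the same complexes as $\rho$ at levels $\geq r_1$, and empty complexes below. So it is good. Therefore every point of
$$\Omega=\{(y,s)\in(x+\ft_L)\times[0,r]:\ e_{U_y^{s+}}e_{\bU_y^{s+}}e\,V_0\neq0\}$$
comes from a datum. By Lemma \ref{levi} a) and \eqref{r1}, $\Omega$ does not change if $P$ is replaced by another parabolic subgroup with Levi factor $L$.

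The set $\Omega$ is closed, because the groups $U_y^{s+}$ and $\bU_y^{s+}$ can only grow under a small perturbation of $(y,s)$. It is stable under $A_L$, which acts cocompactly on $x+\ft_L$. So $s$ attains its minimum on $\Omega$, and we may assume that it does so at our datum. It remains to show that $r=0$.

Suppose $r>0$. Let $\theta\subset V_0$ lie over $\rho$ at level $r+$, and let $C$ be as in Lemma \ref{descent}. By Lemma \ref{sphere}, there is an apartment in which the simplex of $P$ spans a sphere of $\Delta^{r+}(\theta)$ containing $C$. After conjugating the datum, $e$ and $\Omega$ by an element of $K_xU_x$, we may assume that this is an apartment of $L$. The idempotent $e$ still acts as the identity on $\theta^{U^{r_1}}$. Indeed $K_x$ preserves $\theta$, and conjugation by $U_x$ changes the elements of $L^{r_1}$ only by elements of $U^{r_1}$.

Lemma \ref{descent} now gives a datum $(P',y,\rho',r')$ with $r'<r$, whose Levi subgroup contains $L$. By maximality this Levi subgroup is $L$. By Lemma \ref{levi} a) at level $r_1$, we have $e\rho'\neq0$. Hence $(y,r')\in\Omega$, a contradiction.\qed

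\begin{lemma}\label{zero}
There exist $P=LU$, $x\in\cB(L)$ and a cuspidal representation $\rho$ of $L_x$, whose constituents under $L_x^+$ are good, such that $e_{U_x}e_{\bU_x^+}e_\rho V_0\neq0$.
\end{lemma}

\pf Let $\pi\subset V_0$ be an irreducible representation of $G_x$ containing a good representation of $K$. Its constituents under $K$ are conjugate, so they are all good. Choose $P=P_\xi=LU$ minimal such that $\pi^{U_x}\neq0$, and put $J=P_xK$. Let $E\subset\pi$ be an irreducible representation of $J$ with $E^{U_x}\neq0$.

Since $E^{U_x}$ generates $E$ under $K$, every $K$-constituent $\theta$ of $E$ satisfies $\xi\in\Delta^{0+}(\theta)$. By Lemmas \ref{convex} and \ref{sphere}, we may choose the apartment so that $-\xi\in\Delta^{0+}(\theta)$ for one such $\theta$. Thus $E^{\bU^+}\neq0$. Lemma \ref{iwa}, applied to $J=U_xL_x\bU^+$, gives $E=\tilde\rho$ with $\rho=E^{U_x}$. The minimality of $P$ shows that $\rho$ is cuspidal.

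By \eqref{r1} and $E^{\bU^+}\simeq\rho$, the representation $\theta$ lies over a constituent of $\rho|_{L^+}$ at level $0+$. That constituent is good by Lemma \ref{levi}, and so are its conjugates.\qed

\medskip
\noindent{\bf (c) Crossing a wall}
\medskip

Fix $L,x,\rho$ as in Lemma \ref{zero}. The {\it walls} of $x+\ft_L$ are the affine hyperplanes along which the level zero subgroup of a root of $A_L$ jumps. They form a locally finite family. The next lemma is an analogue of the theorem of Howlett and Lehrer [HL].

\begin{lemma}\label{wall}
Let $z\in x+\ft_L$ lie on exactly one wall. For every parabolic subgroup $P=LU$ with Levi factor $L$ and every smooth $V$, the operator $e_{\bU_z}$ is injective on $e_{U_z}e_{\bU_z^+}e_\rho V$.
\end{lemma}

\pf We work at $z$. Write $P=P_\xi$ and $J=P_zK=U_zL_x\bU^+$. The kernel is stable under $L_x$. If it is non-zero, Lemma \ref{iwa} gives a $J$-subrepresentation $E\simeq\tilde\rho$ of $V$ such that
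\begin{equation}\label{hyp}
e_{\bU_z}E^{U_z}=0 .
\end{equation}
By Lemma \ref{levi}, the $K$-constituents of $E$ are good. We shall prove that $gE$ is orthogonal to $E$ for every $g\in\bU_z\setminus\bU^+$. This contradicts \eqref{hyp}: for $0\neq w\in E^{U_z}$, the vector $w_1=e_{\bU^+}w$ is non-zero, and the inner product of $e_{\bU_z}w$ with $w_1$ is then $\|w_1\|^2/[\bU_z:\bU^+]$.

Put $E'=gE$, $J'=gJg^{-1}$ and $\xi'=g\xi$. Suppose that the orthogonal projection $\phi:E'\to E$ is non-zero. It commutes with $J\cap J'\supset K$. Let $\theta$ be a $K$-constituent of its image. Then $\xi,\xi'\in\Delta^{0+}(\theta)$. By Lemmas \ref{convex} and \ref{sphere}, some apartment contains $\xi$ and $\xi'$ and has $\eta=-\xi'-\varepsilon\xi\in\Delta^{0+}(\theta)$. Conjugation by $J$ preserves all our hypotheses on $E$, so we may assume that $P$, $\bar P$ and $L$ are the groups defined by $\xi$ in this apartment.

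We have $J'=P_\eta^+(P_{\xi'})_z$. So $E'$ is generated under $P_\eta^+$ by its $(U_{\xi'})_z$-fixed vectors. Since $e_{U_\eta^+}\phi(E')\neq0$, one of these vectors, say $v$, satisfies
\begin{equation}\label{nz}
e_{U_\eta^+}\phi(v)\neq0 .
\end{equation}
The vector $\phi(v)$ is fixed by $U_{\xi'}^+$ and by $B=(U_{\xi'}\cap L)_z\subset J\cap J'$. As in Lemma \ref{convex}, \eqref{r2} shows that $e_{\bU^+}\phi(v)\neq0$. This is a $B$-fixed vector of $E^{\bU^+}\simeq\rho$. Since $\rho$ is cuspidal, $U_{\xi'}\cap L$ is trivial. As $P_{\xi'}$ is conjugate to $P$, it follows that $L_{\xi'}=L$. In particular $U_\eta=\bU_{\xi'}$. There are two cases.

\smallskip
{\it First case: $\xi$ and $\xi'$ point to the same side of the wall.} Then $J'=J$, so $g$ normalizes $J$. In the reductive quotient at $z$, the group $J$ defines a parabolic subgroup, and $g$ defines a non-trivial element of the opposite unipotent radical. This is impossible, since parabolic subgroups of a finite reductive group are self-normalizing.

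\smallskip
{\it Second case: they point to opposite sides.} Then $\bU_z=(\bU\cap\bU_{\xi'})^+(\bU\cap U_{\xi'})_z$, and this group is contained in $J'$. Put $v'=e_{\bU_z}v\in E'$. We have $e_{U_\eta^+}v'=e_{U_\eta^+}v$, so $\phi(v')\neq0$ by \eqref{nz}. Since $\phi(v')\in E^{\bU^+}$, Lemma \ref{iwa} shows that it is not orthogonal to $E^{U_z}$. So the $\bU_z$-fixed vector $v'$ is not orthogonal to $E^{U_z}$. This contradicts \eqref{hyp}.\qed

\medskip
\noindent{\bf (d) End of the proof of Theorem \ref{compact}}
\medskip

Take $P=P_\xi$, $x$ and $\rho$ from Lemma \ref{zero}. If $L=G$, take $a=1$, $n=1$ and $p_1=q_1=e_\rho$. Otherwise choose any $a$ as in the statement. For $y\in x+\ft_L$ on no wall, let $\tilde\rho_y$ be the representation of $U_yL_x\bU_y$ given by Lemma \ref{iwa}, and put
$$p_y=e_{U_y}e_{\tilde\rho_y},\qquad E_y=p_yV=e_{U_y}e_{\bU_y}e_\rho V .$$
Here $p_y$ is a self-adjoint idempotent. Choose $y_0$ generic and close to $x+\varepsilon\xi$. Then $p_{y_0}V_0\neq0$, and the segment $[y_0,ay_0]$ crosses the walls one at a time, at points $z_1,\dots,z_n$. Choose points $y_1,\dots,y_n=ay_0$ on it, with $z_i$ between $y_{i-1}$ and $y_i$. Then
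$$U_{y_{i-1}}=U_{z_i}^+,\quad\bU_{y_{i-1}}=\bU_{z_i},\quad U_{y_i}=U_{z_i},\quad\bU_{y_i}=\bU_{z_i}^+ .$$
By Lemma \ref{iwa}, and Lemma \ref{wall} applied to $\bar P$, the operator $e_{U_{y_i}}$ maps $E_{y_{i-1}}$ injectively into $E_{y_i}$. These spaces are finite-dimensional and $E_{y_n}=aE_{y_0}$. So all these maps are isomorphisms.

Iterating, $e_{U_{a^my_0}}$ is an isomorphism from $E_{y_0}$ onto $E_{a^my_0}$ for every $m\geq0$. Since the groups $U_{a^my_0}$ exhaust $U$, the projection $E_{y_0}\to e_\rho V_U$ is injective. It is also surjective, because any vector of $e_\rho V$ is fixed by $\bU_{a^my_0}$ for large $m$. This proves that $e_\rho(V_0)_U\neq0$, and it proves a) with $H_i=G_{z_i}$ and $p_i=p_{y_{i-1}}$.

The automorphism $a^{-1}e_{U_{y_n}}\cdots e_{U_{y_1}}$ of $E_{y_0}$ corresponds to $a^{-1}$ on $e_\rho V_U$. A non-degenerate invariant form on $V$ is non-degenerate on each $E_{y_i}$, and $a$ is an isometry. The map $E_{y_{i-1}}\to E_{y_i}$, followed by its adjoint, is $q_i=p_ie_{U_{y_i}}p_i$. Taking determinants gives b).\qed

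\section{A correspondence for Hermitian representations}

\subsection{Correspondence between the categories}

Fix a Levi subgroup $M$ and an irreducible unitary cuspidal representation $\sigma$ of $M$. Put $\fa=X^*(M)\otimes\R$, and let $\sigma_\nu$ be the unramified twist of $\sigma$ by $\nu\in\fa_\C$. Let $\cC$ be the category of representations of $G$ of finite length whose constituents have a cuspidal support of the form $(M,\sigma_\nu)$ with $\nu\in\fa$. Every irreducible representation lies in such a category. We write $I$ for normalized induction and $r_P$ for normalized restriction.

Let $W$ be the stabilizer of $\sigma$ in $N_G(M)/M$. The Harish-Chandra $\mu$-functions determine a root system $\Sigma\subset\fa$ with real parameters $k_\alpha$. A choice of positive roots gives $W=W(\Sigma)\rtimes R$. In [So1] one also finds a $2$-cocycle $\natural$ of $R$, which we may take of modulus one.

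Let $S$ be the algebra of polynomial functions on $\fa_\C$. Put $\varphi^w(\nu)=\varphi(w\nu)$, and let $x_\alpha\in\fa^*$ be the coroot of $\alpha$. The algebra $\HH=\C[W,\natural]\otimes S$ is defined by the relations
$$\varphi N_r=N_r\varphi^r\quad(r\in R),\qquad\varphi N_s-N_s\varphi^s=k_\alpha\frac{\varphi-\varphi^s}{x_\alpha}\quad(s=s_\alpha\text{ simple}),$$
where $(N_w)$ is the standard basis of $\C[W,\natural]$. Its centre is $S^W$. A finite-dimensional module is {\it tempered} if $e^\eta$ has polynomial growth on it when $\eta$ runs through a fixed closed Weyl chamber $\mathfrak c\subset\fa^*$. This chamber is the dominant or the antidominant one according to conventions, and the choice plays no role below.

Let $\cD=\fa+iB$, where $B$ is a small open $W$-stable ball centred at $0$. Let $\cO$ be the ring of holomorphic functions on $\cD$, and put $\Han=\HH\otimes_{S^W}\cO^W$. Realize all the $I_P(\sigma_\nu)$ on one pre-Hilbert space $I$ by the compact picture. Then $\cM=I\otimes\cO$ is a representation of $G$ over $\cO$. We use the following results of Solleveld. For a) and b), see [So1], Theorems B and C and \S\S6--7. For c), see [So2], and [So1], \S8, [So3], \S1 for the twisted case.

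\begin{theo}[Solleveld]\label{sol}
For a suitable $P$ with Levi factor $M$ and for $B$ small, the following holds.

a) The action of $\cO$ on $\cM$ extends to a right action of $\Han$ commuting with $G$. The bimodule $\cM$ gives a Morita equivalence between $\Han$ and the Bernstein block of $\sigma$, with scalars extended from its centre to $\cO^W$. In particular, $\cM^H$ is a finitely generated projective $\Han$-module for every compact open subgroup $H$. The functor
$$\Phi(X)=\cM\otimes_{\Han}X$$
is an equivalence from the finite-dimensional $\HH$-modules with real weights to $\cC$. The dimension of $X$ is the number of constituents of $r_{\bar P}\Phi(X)$ of the form $\sigma_\nu$, $\nu\in\fa$.

b) Such a module $X$ is tempered if and only if $\Phi(X)$ is.

c) The restrictions to $\C[W,\natural]$ of the irreducible tempered modules with real weights are linearly independent in the Grothendieck group.
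\end{theo}

We also use Drinfeld's presentation [Dr]. For $\eta\in\fa^*$ put
$$A_\eta=\tfrac12\sum_{\alpha>0}k_\alpha\eta(\alpha)N_{s_\alpha},\qquad\tilde\eta=\eta-A_\eta .$$
Then $\HH$ is generated by $\C[W,\natural]$ and the $\tilde\eta$, with the relations
$$\tilde\eta N_w=N_w\widetilde{\eta^w},\qquad[\tilde\eta,\tilde\eta']=-[A_\eta,A_{\eta'}] .$$
It follows that $\HH$ has an antilinear anti-involution with $N_w^*=N_w^{-1}$ and $\tilde\eta^*=-\tilde\eta$. This defines Hermitian and unitarizable modules. It also follows that $\HH$ has an automorphism $N_w\mapsto\det(w)N_w$, $\tilde\eta\mapsto\tilde\eta$, which commutes with $*$. We denote by $X\otimes\det$ the twist of $X$ by this automorphism. It is unitarizable if and only if $X$ is.

\subsection{Correspondence between the forms}

Forms are antilinear in the first variable. We write $X^h$ and $V^h$ for Hermitian duals, and put $\varphi^\vee(\nu)=\overline{\varphi(-\bar\nu)}$.

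\begin{prop}\label{forms}
There is a natural isomorphism $\Phi(X^h)\simeq\Phi(X)^h$. It induces a bijection between invariant Hermitian forms on $X$ and on $\Phi(X)$, which preserves non-degeneracy. The positive form on $I_P(\sigma)$ corresponds to a positive form.
\end{prop}

\pf We construct an $\Han$-valued form on $\cM$, in three steps.

\smallskip
{\it Step 1: a form on $\Han$.} Define $\pr(\sum N_w\varphi_w)=\varphi_1$. For $\eta\in\fa^*$ we have
$$\eta^*N_w=-N_w\eta^w+N_wA_{\eta^w}+A_\eta N_w .$$
The last two terms contribute to $\pr$ only if $w=s_\alpha$, and then their contributions cancel. Hence $\pr(\varphi^*b)=\varphi^\vee\pr(b)$ for $\varphi\in S$ and $b\in\HH$. In particular $\varphi^*=\varphi^\vee$ on the centre, so $*$ extends to $\Han$. The form $\beta_0(b,b')=\pr(b^*b')$ is then
$$\beta_0\Big(\sum N_w\varphi_w,\sum N_w\psi_w\Big)=\sum\varphi_w^\vee\psi_w .$$

Extend scalars to the fraction field of $\cO^W$. The elements $\iota_s=(N_sx_\alpha-k_\alpha)(x_\alpha+k_\alpha)^{-1}$ and $\iota_r=N_r$ generate a copy of $\C[W,\natural]$, with basis $(\iota_w)$. They satisfy $\varphi\iota_w=\iota_w\varphi^w$, and together with the functions they generate the extended algebra ([Lu], \S5). We have
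$$N_w\iota_s=N_{ws}\frac{x_\alpha}{x_\alpha+k_\alpha}-N_w\frac{k_\alpha}{x_\alpha+k_\alpha}.$$
Since $x_\alpha^\vee=-x_\alpha$, these elements are again orthonormal for $\beta_0$. The same is true of the $N_w\iota_r$. Therefore
\begin{equation}\label{inv0}
\pr(\iota_w^*\,b\,\iota_w)=\pr(b)^w .
\end{equation}

\smallskip
{\it Step 2: an $\cO$-valued form on $\cM$.} The form $\beta(f,g)(\nu)=(f(-\bar\nu),g(\nu))$ is $G$-invariant, and it is unimodular on each $\cM^H$. We have $(f\iota_w)(\nu)=R_w(\nu)f(w\nu)$, where $R_w(\nu)$ is a meromorphic intertwining operator. As $I_P(\sigma_\nu)$ is generically irreducible,
$$\beta(f\iota_w,g\iota_w)=c_w\,\beta(f,g)^w$$
for meromorphic functions $c_w=c_w^\vee$. They satisfy $c_{ww'}=c_w^{w'}c_{w'}$.

Each $c_w$ is a unit of $\cO$. This is clear for $w\in R$. For $s=s_\alpha$ simple, let $d$ be the determinant of $R_s$ on a non-zero space $I^H$. It is holomorphic outside $x_\alpha=-k_\alpha$, and $dd^s=1$. So $d$ is a unit times a power of $(x_\alpha-k_\alpha)/(x_\alpha+k_\alpha)$. Hence $c_s^{\dim I^H}=d^\vee d$ is a unit.

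The map $w\mapsto c_w(0)$ is a homomorphism to $\R_{>0}$, so it is trivial. Let $\ell_w$ be the logarithm of $c_w$ vanishing at $0$, and put $\ell=|W|^{-1}\sum_w\ell_w$. Then $\ell=\ell^w+\ell_w$ and $\ell^\vee=\ell$. Replacing $\beta$ by $e^{-\ell}\beta$ does not change it at $\nu=0$, and gives
\begin{equation}\label{inv1}
\beta(f\iota_w,g\iota_w)=\beta(f,g)^w .
\end{equation}

\smallskip
{\it Step 3: an $\Han$-valued form on $\cM$.} As $\beta_0$ is unimodular, there is a unique $\langle f,g\rangle\in\Han$ such that
$$\pr(\langle f,g\rangle b)=\beta(f,gb)\qquad\text{for all }b\in\Han .$$
This form is $G$-invariant, and $\langle f,gb\rangle=\langle f,g\rangle b$. The identity $\langle fb,g\rangle=b^*\langle f,g\rangle$ holds for $b\in\cO$ by Step 1, and for $b=\iota_w$ by \eqref{inv0} and \eqref{inv1}. So it holds for all $b$. Applying $\pr$ once more gives $\langle g,f\rangle=\langle f,g\rangle^*$. Composition with $\pr$ identifies $\Hom_{\Han}(\cM^H,\Han)$ with $\Hom_\cO(\cM^H,\cO)$. So $\langle\,,\rangle$ is unimodular on the projective module $\cM^H$.

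The formula $(f\otimes v,g\otimes v')=(v,\langle f,g\rangle v')$ therefore identifies $\Phi(X^h)$ with $\Phi(X)^h$. It commutes with taking the conjugate transpose of a sesquilinear form. As $\Phi$ is fully faithful, we obtain the bijection. Finally, the form $\beta_0$ evaluated at $0$ is a positive form on $\Han\otimes_\cO\C_0$. It corresponds to $\beta$ evaluated at $0$, which is the positive form on $I_P(\sigma)$.\qed

\medskip
\noindent{\bf Remark.} Theorem \ref{sol} a) and this proof apply to modules with additional scalars. Consider a family $V_t=I_Q(\pi_{t\lambda})$, where $\pi$ is a representation of finite length of a Levi subgroup, $t$ runs through a compact real interval, and the cuspidal supports stay in $\cD$. It is a module over the ring of analytic functions of $t$, on which $\cO^W$ acts through the cuspidal support. So it comes from an analytic family $X_t$ of $\HH$-modules. An analytic family of Hermitian forms on $V_t$ comes from one on $X_t$. The Jantzen filtrations and the forms on their layers correspond, because they are defined by the morphism from the family to its Hermitian dual.

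\subsection{Tempered modules}

The next proposition is known (see [BM2] and [COT]). We include a proof by integration over a chamber, an idea taken from [COT], in order to cover twisted algebras.

\begin{prop}\label{temp}
Every irreducible tempered $\HH$-module is unitarizable.
\end{prop}

\pf Give $X$ an inner product for which the $N_w$ are unitary. For $\varepsilon>0$ put
$$h(v,v')=\int_{\mathfrak c}e^{-\varepsilon|\xi|}(e^\xi v,e^\xi v')\,d\xi,\qquad B_\varepsilon(v,v')=\sum_{w}h(N_wv,N_wv').$$
The form $B_\varepsilon$ is positive definite and $W$-invariant. Let us compute $B_\varepsilon(\tilde\eta v,v')+B_\varepsilon(v,\tilde\eta v')$. Write $N_w\tilde\eta=(\eta_w-A_{\eta_w})N_w$. The terms coming from the $A_{\eta_w}$ cancel under the substitutions $w\mapsto s_\alpha w$, since $\eta_{s_\alpha w}(\alpha)=-\eta_w(\alpha)$. What remains is
$$\sum_w\int_{\mathfrak c}e^{-\varepsilon|\xi|}\,\partial_{\eta_w}(e^\xi N_wv,e^\xi N_wv')\,d\xi .$$
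Integrate by parts. On the wall of a simple root $\alpha$, the operator $e^\xi$ commutes with $N_{s_\alpha}$, so the boundary terms of $w$ and $s_\alpha w$ cancel. Hence
$$|B_\varepsilon(\tilde\eta v,v')+B_\varepsilon(v,\tilde\eta v')|\leq\varepsilon|\eta|\,B_\varepsilon(v,v)^{1/2}B_\varepsilon(v',v')^{1/2}.$$
Any limit point of $B_\varepsilon/\|B_\varepsilon\|$ as $\varepsilon\to0$ is a non-zero invariant positive semidefinite form. It is definite because $X$ is irreducible.\qed

\subsection{The involution}

Recall from [Au] that $\hat\pi=\pm\sum_Q(-1)^{\dim A_Q}I_Qr_Q(\pi)$ in the Grothendieck group, where $Q$ runs over the standard parabolic subgroups. We extend $\pi\mapsto\hat\pi$ additively to the Grothendieck group of $\cC$. It commutes with parabolic induction, and $r_P(\hat V)=r_{\bar P}(V)$ for every $P$ with Levi factor $M$.

\begin{prop}\label{dual}
If $X$ is irreducible with real weights, the Aubert dual of $\Phi(X)$ is $\Phi(X\otimes\det)$.
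\end{prop}

\pf Put $d=\dim\fa$. For $\pi\in\cC$ irreducible, $\hat\pi$ is the only irreducible representation $\pi'$ with $\Ext^d_G(\pi,\pi')\neq0$ ([SS], [NP], Theorem 1). Extension groups between modules of finite length can be computed after completing at the central character, so $\Phi$ preserves them. It is therefore enough to prove that $\Ext^d_\HH(X,X\otimes\det)\neq0$. This will also show that $X\otimes\det$ has the same central character as $X$.

We use the Koszul resolution, as in [Ch]. Let $(\eta_j)$ be a basis of $\fa^*$, and let $i_j$ be the contractions with the dual basis. On the projective modules $\HH\otimes_{\C[W,\natural]}(\Lambda^m\fa^*\otimes X)$ put
$$\partial(b\otimes\omega\otimes v)=\sum_j\big(b\tilde\eta_j\otimes i_j\omega\otimes v-b\otimes i_j\omega\otimes\tilde\eta_jv\big).$$
This is well defined by $W$-equivariance. It does not change if $\tilde\eta_j$ is replaced by $\eta_j$, because the contraction of $\omega$ with a root $\alpha$ is fixed by $s_\alpha$. So, as a complex of $S$-modules, it is the Koszul resolution of $X$.

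The cochains of degree $d$ with values in $X\otimes\det$ are the $W$-endomorphisms of $X$. The coboundaries are sums of commutators with the $\tilde\eta_j$, so they have trace zero. Hence the identity is not a coboundary.\qed

\section{Signatures and their consequences}

We keep $(M,\sigma)$ fixed. A {\it discrete pair} is a pair $(L,\delta)$, where $L\supset M$ is a Levi subgroup and $\delta$ is a square-integrable representation of $L$ with cuspidal support $\sigma_\nu$, $\nu\in\fa$. Let $\cT$ be the set of irreducible tempered representations in $\cC$. Each of them is a constituent of $I(\delta)$ for some discrete pair, and there are finitely many such pairs ([Wa]).

\subsection{Two lemmas}

Here we draw from Theorem \ref{compact} the two facts we need. Apply it to a non-zero $V_0\in\cC$. By Mackey's formula, a representation induced from a proper parabolic subgroup of $L$ cannot contain the cuspidal representation $\rho$. So the constituents of $(V_0)_U$ which contain $\rho$ are cuspidal, and $L$ is conjugate to $M$. We may thus assume that $L=M$.

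\begin{lemma}\label{count}
Let $V=\Phi(X)$ be a rational combination of objects of $\cC$. If the restriction of $V$ to every compact open subgroup is zero, then $\dim X=0$.
\end{lemma}

\pf For $P'$ with Levi factor $M$, let $n_{P'}(V)$ be the number of constituents of $r_{P'}V$ of the form $\sigma_\nu$, $\nu\in\fa$. We claim that it does not depend on $P'$. By passing through adjacent parabolic subgroups, we reduce to the case where $M$ is maximal and $V$ is irreducible. If $W\neq1$, its non-trivial element exchanges $P'$ and $\bar P'$. If $W=1$, then $V=I(\sigma_\nu)$ by Theorem \ref{sol}, and both numbers are $1$.

So $n_{P'}(V)=\dim X$ for all $P'$. By conjugation, every conjugate ${}^w\sigma$ under $N_G(M)$ is the unitary part of exactly $\dim X$ constituents of $r_{P'}V$. Now apply Theorem \ref{compact} to $V_0=I(\sigma)$. We get $\dim p_1V=\dim e_\rho V_U=c\dim X$, with a constant $c>0$.\qed

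\begin{lemma}\label{size}
Let $(L,\delta)$ be a discrete pair with $L\neq M$, and put $V=I(\delta)$. Let $V'$ be a representation with a non-degenerate invariant Hermitian form, whose class in the Grothendieck group is $\hat V$. Then some irreducible representation of some compact open subgroup has a larger multiplicity in $V$ than in $V'$.
\end{lemma}

\pf Apply Theorem \ref{compact} to $V_0=V$, and let $P=MU$ be the resulting parabolic subgroup. In the Grothendieck group we have $r_PV'=r_{\bar P}V=(r_PV)^h$, by Casselman's duality. So the constituents of $r_PV'$ are obtained from those of $r_PV$ by changing the sign of the real part of the exponent. Therefore
$$\dim e_\rho r_PV'=\dim e_\rho r_PV,\qquad|\det(a\mid e_\rho r_PV')|=|\det(a\mid e_\rho r_PV)|^{-1}.$$
The real parts of the exponents of $r_PV$ are non-zero, since $\delta$ is square-integrable and not cuspidal. By Casselman's criterion they lie in the closed cone spanned by the roots of $P$. As $|\alpha(a)|>1$ for all these roots, the eigenvalues of $a$ on $r_PV$ all have modulus $>1$. So the two determinants have different moduli. The same is true for the unnormalized Jacquet modules, since the dimensions agree.

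Suppose that every multiplicity in $V$ is at most the multiplicity in $V'$. By Theorem \ref{compact} a), $\dim p_iV=\dim p_iV'$. Hence the two multiplicities are equal for each irreducible representation of $H_i$ on which $p_i\neq0$. Thus $\det(q_i\mid p_iV)=\det(q_i\mid p_iV')$ for all $i$. This contradicts Theorem \ref{compact} b).\qed

\subsection{On the signs}

Let $\tau\in\cT$. By Theorem \ref{sol} b) and Proposition \ref{temp}, the positive form on $\tau$ corresponds to a definite form on the associated $\HH$-module. Let $\epsilon(\tau)=\pm1$ be its sign. We also write $\epsilon$ for the endomorphism $\tau\mapsto\epsilon(\tau)\tau$ of $\Z\cT$.

\begin{lemma}\label{const}
For a discrete pair $(L,\delta)$, the sign $\epsilon$ is constant on the constituents of $I(\delta)$. It is $+1$ if $L=M$.
\end{lemma}

\pf Consider the unitary family $I(\delta_{it\lambda})$, for $t$ small and $\lambda\in X^*(L)\otimes\R$ generic. It comes from a family $X_t$ with non-degenerate Hermitian forms. The real parts of the weights of $X_t$ vary continuously in a finite set. So they are constant, and $X_t$ is tempered. For generic $t$ the module $X_t$ is irreducible ([Wa], IV.2.2), so its form is definite by Proposition \ref{temp}. By continuity the form on $X_0$ is definite. The last assertion is contained in Proposition \ref{forms}.\qed

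\medskip
A {\it test idempotent} is a self-adjoint idempotent $e$ of $\cH(G)$ or of $\C[W,\natural]$. For $V=\Phi(X)$ in $\cC$, let $d_e(V)$ be the dimension of $eV$ in the first case and of $eX$ in the second. If $V$ has a non-degenerate invariant Hermitian form, let $\sg_e(V)$ be the signature (positive index minus negative index) of that space. We extend $d_e$ and $\sg_e$ linearly to $\Z\cT$, giving each $\tau$ its positive form. Thus, on $\Z\cT$,
\begin{equation}\label{sgn}
\sg_e=d_e\quad(e\in\cH(G)),\qquad\sg_e=d_e\circ\epsilon\quad(e\in\C[W,\natural]).
\end{equation}
The following is Vogan's signature theorem ([Vo], [BM1]). We recall its proof in order to treat both kinds of idempotents with the same coefficients.

\begin{prop}\label{vogan}
a) For $V\in\cC$ there is a unique $t(V)\in\Z\cT$ with $d_e(V)=d_e(t(V))$ for all test idempotents. If $V$ is induced from a Levi subgroup $L$, then $t(V)$ involves only constituents of the $I(\delta')$, for discrete pairs $(L',\delta')$ with $\dim L'\leq\dim L$.

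b) If $V$ has a non-degenerate invariant Hermitian form, there is $s(V)\in\Z\cT$ with $\sg_e(V)=\sg_e(s(V))$ for all test idempotents.
\end{prop}

\pf a) Write the inducing representation in the Langlands basis of $L$ (take $L=G$ in general). Then $V$ is an integral combination of representations $I(\tau_\lambda)$, with $\tau$ tempered on a Levi subgroup of $L$ and $\lambda$ real. The numbers $d_e$ are constant in the family $I(\tau_{t\lambda})$, so we may replace $\lambda$ by $0$. Uniqueness follows from Theorem \ref{sol} c).

b) An irreducible subrepresentation $V_1$ of $V$ is either an orthogonal summand or isotropic. In the second case $V_1^\perp/V_1$ has the same signatures as $V$. So it suffices to treat an irreducible $V$. If it is tempered, there is nothing to prove.

Otherwise let $V$ be the Langlands quotient of $I(\tau_\lambda)$, with cuspidal support $\sigma_\nu$. The number $b(V)=|\nu|^2-|\lambda|^2$ is the squared norm of the real part of the cuspidal support of $\tau$. So it takes finitely many values on $\cC$. For $t>0$, the constituents of $I(\tau_{t\lambda})$ other than the Langlands quotient have a larger value of $b$ ([BW], XI.2.13). We argue by descending induction on $b$.

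Since $V$ is Hermitian, the long intertwining operator defines invariant Hermitian forms on $I(\tau_{t\lambda})$ for $t>0$, whose radical is the kernel of the Langlands quotient. After multiplication by a power of $t$, they are analytic near $[0,1]$. They are non-degenerate except at finitely many points. Between these points, each $\sg_e$ is constant. At any point $t_0$, let $V_j$, $j\geq0$, be the layers of the Jantzen filtration. By the remark after Proposition \ref{forms}, for both kinds of $e$ the signature just to the right of $t_0$ is $\sum_j\sg_e(V_j)$, and just to the left it is $\sum_j(-1)^j\sg_e(V_j)$.

At $t_0=0$ all the layers are tempered. At $t_0>0$ the induction hypothesis applies to the layers with $j\geq1$, and only these contribute to the jump. At $t_0=1$ the layer of index $0$ is $V$. Adding up from $0$ to $1$ gives the result.\qed

\medskip
If the form on $X$ is positive, then $\sg_e=d_e$ on $V=\Phi(X)$ for all $e\in\C[W,\natural]$. By \eqref{sgn} and Theorem \ref{sol} c), this means that
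\begin{equation}\label{pos}
s(V)=\epsilon\,t(V).
\end{equation}

\begin{prop}\label{sign}
We have $\epsilon(\tau)=1$ for every $\tau\in\cT$.
\end{prop}

\pf Otherwise, choose a discrete pair $(L,\delta)$ of sign $-1$ with $\dim L$ minimal. By Lemma \ref{const}, $L\neq M$. Write $I(\delta)=\Phi(X)$. The module $X$ is a direct sum of irreducible tempered modules, so $X\otimes\det$ has a positive invariant form. Give $V'=\Phi(X\otimes\det)$ the corresponding form. By Proposition \ref{dual}, the class of $V'$ is the Aubert dual of $I(\delta)$, that is, $I(\hat\delta)$.

By the definition of the involution, $\hat\delta$ is $\pm\delta$ plus a combination of representations induced from proper Levi subgroups of $L$. So Proposition \ref{vogan} a) and the minimality of $L$ give
$$t(V')=\pm I(\delta)+t_0,\qquad\epsilon\,t_0=t_0 .$$
By \eqref{pos}, $s(V')=\mp I(\delta)+t_0$. For every self-adjoint idempotent $e\in\cH(G)$, the negative index of the form on $eV'$ is therefore
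$$\tfrac12\big(d_e(V')-\sg_e(V')\big)=\pm\dim eI(\delta).$$
An index is non-negative, so the sign is $+$. An index is also at most the dimension, so $\dim eI(\delta)\leq\dim eV'$ for all such $e$. Taking for $e$ the central idempotents of the compact open subgroups, we contradict Lemma \ref{size}.\qed

\subsection{Consequences for unitarizability}

\begin{theo}\label{equiv}
Let $X$ be a finite-dimensional $\HH$-module with real weights. Then $X$ is unitarizable if and only if $\Phi(X)$ is.
\end{theo}

\pf By Proposition \ref{forms}, we may assume that $X$ and $V=\Phi(X)$ carry corresponding non-degenerate forms. Put $n=\frac12(t(V)-s(V))$. By \eqref{sgn} and Proposition \ref{sign}, for every test idempotent $e$ the negative index of $eV$, or of $eX$, is $d_e(n)$.

If the form on $X$ is positive, then $n=0$ by \eqref{pos}, so the form on $V$ is positive. Conversely, if the form on $V$ is positive, the restriction of $n$ to every compact open subgroup is zero. Lemma \ref{count} then gives $d_e(n)=0$ for $e=1\in\C[W,\natural]$. This number is the negative index of $X$.\qed

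\begin{theo}\label{main}
Let $G$ be a connected reductive group over a non-archimedean local field. An irreducible representation $\pi$ of $G$ is unitarizable if and only if $\hat\pi$ is.
\end{theo}

\pf Choose $(M,\sigma)$ with $\pi\in\cC$, and write $\pi=\Phi(X)$. Then $\hat\pi=\Phi(X\otimes\det)$ by Proposition \ref{dual}. The modules $X$ and $X\otimes\det$ are simultaneously unitarizable. Apply Theorem \ref{equiv}.\qed

\begin{cor}
The Aubert dual of an irreducible tempered representation of $G$, in particular of a square-integrable one, is unitarizable.
\end{cor}

\begin{cor}\label{transfer}
Let $(M,\sigma)$ and $(M',\sigma')$ be unitary cuspidal pairs of two groups $G$ and $G'$, possibly over different fields. Suppose that their data $(\fa,\Sigma^+,W,k,\natural)$ are isomorphic. Then there is an equivalence between the categories $\cC$ and $\cC'$ which preserves temperedness and unitarizability, and commutes with Aubert duality on irreducible representations.
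\end{cor}

\pf The two algebras are isomorphic, compatibly with $*$ and with the twist by $\det$. Compose the two equivalences, and use Theorem \ref{sol} b), Theorem \ref{equiv} and Proposition \ref{dual}.\qed

\medskip
\noindent{\bf Comments.}

1) For $G=GL_r(D)$, the first corollary gives a local proof, in any characteristic, of the unitarizability of the duals of square-integrable representations considered in [Ba].

2) When $G'$ is an inner form of $G$, Corollary \ref{transfer} is a transfer of unitary representations. It should not be confused with the morphism ${\bf LJ}$ of [Ba], and we claim no character identity for it.

3) Theorem \ref{equiv} identifies the unitary dual of $G$ with the disjoint union, over the conjugacy classes of unitary cuspidal pairs, of the sets of irreducible unitarizable $\HH$-modules with real weights. It does not determine these sets.

\section{Bibliography}

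[AFMO] J. Adler, J. Fintzen, M. Mishra, K. Ohara, Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms, arXiv:2408.07805.

[Ar] J. Arthur, {\it The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

[At] H. Atobe, The Zelevinsky-Aubert duality for classical groups, {\it RIMS K\^oky\^uroku} 2204.

[Au] A.-M. Aubert, Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique, {\it Trans. AMS} 347 (1995); erratum, 348 (1996).

[Ba] A. I. Badulescu, Correspondance de Jacquet-Langlands \'etendue \`a toutes les repr\'esentations, arXiv:math/0201142.

[BC] D. Barbasch, D. Ciubotaru, Unitary equivalences for reductive $p$-adic groups, {\it Amer. J. Math.} 135 (2013).

[Be] J. Bernstein, $P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$, {\it Lecture Notes in Math.} 1041, 1984.

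[BHLS] A. I. Badulescu, G. Henniart, B. Lemaire, V. S\'echerre, Sur le dual unitaire de $GL_r(D)$, {\it Amer. J. Math.} 132 (2010).

[BM1] D. Barbasch, A. Moy, A unitarity criterion for $p$-adic groups, {\it Invent. Math.} 98 (1989).

[BM2] D. Barbasch, A. Moy, Reduction to real infinitesimal character in affine Hecke algebras, {\it J. AMS} 6 (1993).

[BR] A. I. Badulescu, D. Renard, Sur une conjecture de Tadi\'c, {\it Glas. Mat.} 39 (2004).

[BW] A. Borel, N. Wallach, {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

[Ch] K. Y. Chan, Duality for Ext-groups and extensions of discrete series for graded Hecke algebras, {\it Adv. Math.} 294 (2016).

[Ci] D. Ciubotaru, Types and unitary representations of reductive $p$-adic groups, {\it Invent. Math.} 213 (2018).

[CMO] T. Crisp, E. Meir, U. Onn, A variant of Harish-Chandra functors, {\it J. Inst. Math. Jussieu} 18 (2019).

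[COT] D. Ciubotaru, E. Opdam, P. Trapa, Algebraic and analytic Dirac induction for graded affine Hecke algebras, {\it J. Inst. Math. Jussieu} 13 (2014).

[Da] J.-F. Dat, Finitude pour les repr\'esentations lisses de groupes $p$-adiques, {\it J. Inst. Math. Jussieu} 8 (2009).

[Dr] V. Drinfeld, Degenerate affine Hecke algebras and Yangians, {\it Funct. Anal. Appl.} 20 (1986).

[Ha] M. Hanzer, The unitarizability of the Aubert dual of strongly positive square integrable representations, {\it Israel J. Math.} 169 (2009).

[HL] R. Howlett, G. Lehrer, On Harish-Chandra induction and restriction for modules of Levi subgroups, {\it J. Algebra} 165 (1994).

[JW] S. Johnson, M. Weissman, Types and collapse for cuspidal representations of groups acting on trees, arXiv:2607.27590.

[KL] B. Kleiner, B. Leeb, Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings, {\it Publ. Math. IH\'ES} 86 (1997).

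[KP] T. Kaletha, G. Prasad, {\it Bruhat-Tits theory: a new approach}, Cambridge Univ. Press, 2023.

[Lu] G. Lusztig, Affine Hecke algebras and their graded version, {\it J. AMS} 2 (1989).

[MP] A. Moy, G. Prasad, Unrefined minimal $K$-types for $p$-adic groups, {\it Invent. Math.} 116 (1994).

[NP] M. Nori, D. Prasad, On a duality theorem of Schneider-Stuhler, {\it J. reine angew. Math.} 762 (2020).

[Qi] C. Qin, An involution for Hecke algebras, arXiv:2505.17401.

[Sec] V. S\'echerre, Proof of the Tadi\'c conjecture (U0) on the unitary dual of $GL_m(D)$, {\it J. reine angew. Math.} 626 (2009).

[Ser] J.-P. Serre, Compl\`ete r\'eductibilit\'e, S\'eminaire Bourbaki, {\it Ast\'erisque} 299 (2005).

[So1] M. Solleveld, Endomorphism algebras and Hecke algebras for reductive $p$-adic groups, {\it J. Algebra} 606 (2022); arXiv:2005.07899, with the appendix of 2023.

[So2] M. Solleveld, Homology of graded Hecke algebras, {\it J. Algebra} 323 (2010).

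[So3] M. Solleveld, Graded Hecke algebras and equivariant constructible sheaves on the nilpotent cone, arXiv:2205.07490.

[SS] P. Schneider, U. Stuhler, Representation theory and sheaves on the Bruhat-Tits building, {\it Publ. Math. IH\'ES} 85 (1997).

[Ta] M. Tadi\'c, Classification of unitary representations in irreducible representations of general linear group (non-archimedean case), {\it Ann. Sci. ENS} 19 (1986).

[Vo] D. Vogan, Unitarizability of certain series of representations, {\it Ann. of Math.} 120 (1984).

[Wa] J.-L. Waldspurger, La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra, {\it J. Inst. Math. Jussieu} 2 (2003).

\end{document}
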